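\documentclass[leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\title{\bf Tame coverings determine totally real number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{itheorem}{Theorem}
\newtheorem*{icorol}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corol}[prop]{Corollary}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\re}{Re}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\cO{{\mathcal O}}
\def\p{{\mathfrak p}}
\def\m{{\mathfrak m}}

\begin{document}
\maketitle

This paper asks whether an arithmetic scheme of dimension one can be recognized from its tame
coverings. By an {\bf arithmetic curve} we mean a nonempty open subscheme $X$ of
$\Spec(\cO_K)$, where $K$ is a number field. Its boundary $S=\Spec(\cO_K)-X$ is a finite set.
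The tame fundamental group $\pi_1^t(X)$ is the Galois group of the maximal extension $K_X|K$
which is unramified at the closed points of $X$ and tamely ramified at $S$; real places may
become complex. All open subgroups of $\pi_1^t(X)$ have finite abelianization. This is the
one-dimensional case of the finiteness theorem of Schmidt \cite{Sch}. We show that, for totally
real $K$ and sufficiently small $X$, the orders of these finite groups suffice to recover $K$.

\medskip
Over a finite field, an affine hyperbolic curve is determined by its tame fundamental group
(Tamagawa \cite{Ta}). A number field is determined by its absolute Galois group (Neukirch
\cite{Ne}, Uchida \cite{Uc}), and this has been extended to several quotients. Sa\"{\i}di and
Tamagawa \cite{S-T} treat the $3$-step solvable quotient. Ivanov \cite{Iv2} and Shimizu
\cite{Sh1}, \cite{Sh2} treat ramification restricted to suitable sets of positive density.
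Karshon and Shusterman \cite{K-S} prove a tamely ramified variant. In all of these results
infinitely many primes may ramify. For finite $S$, with wild ramification allowed, Ivanov
\cite{Iv1} recovers the decomposition groups at $S$ once a $p$-adic cyclotomic character is
given. The group $\pi_1^t(X)$ has no such character, since none of its open subgroups maps onto
$\Z_p$. We know of no earlier result which recovers a number field from this group.

Let us call $X$ {\bf\boldmath $B$-small} if all prime numbers $\leq B$ are invertible on $X$.

\begin{itheorem}\label{i1}
There are numbers $B(K)$, one for each totally real number field $K$, with the following
property. Let $K$, $K'$ be totally real, let $X\subset\Spec(\cO_K)$ be $B(K)$-small and let
$X'\subset\Spec(\cO_{K'})$ be $B(K')$-small. Then every isomorphism of profinite groups
\[
\sigma:\pi_1^t(X)\longrightarrow\pi_1^t(X')
\]
determines a field isomorphism $\gamma(\sigma):K\to K'$, and $X$ and $X'$ have the same number
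of boundary points. The assignment $\gamma$ respects composition and is trivial on inner
automorphisms. If $\sigma$ is induced by a field isomorphism, then $\gamma(\sigma)$ is that
isomorphism.
\end{itheorem}

No compatibility of $\sigma$ with inertia groups, complex conjugations or roots of unity is
assumed. Apart from the primes above $p\leq B(K)$, the boundary is an arbitrary finite set. For
a cofinal system of open subschemes we recover the curve itself.

\begin{icorol}
Let $K$, $K'$ be totally real, $X=\Spec(\cO_K[1/B!])$ and $X'=\Spec(\cO_{K'}[1/B'!])$, with
integers $B\geq B(K)$ and $B'\geq B(K')$. Then the natural map
\[
\Isom(X,X')\longrightarrow\Isom\big(\pi_1^t(X),\pi_1^t(X')\big)/\text{\rm inner automorphisms}
\]
has a functorial retraction. In particular, $X\cong X'$ if and only if
$\pi_1^t(X)\cong\pi_1^t(X')$.
\end{icorol}

The formulation by a retraction follows Schmidt and Stix \cite{S-S}, who prove such a statement
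for \'etale homotopy types of certain varieties. Our second theorem says that $\sigma$ itself
comes from a field isomorphism on any prescribed finite totally real quotient, once $X$ is
small enough.

\begin{itheorem}\label{i2}
Let $M|K$ be a finite, tamely ramified Galois extension of totally real fields. There is a
number $B\geq B(K)$ such that the following holds in the situation of theorem~\ref{i1} whenever
$X$ is $B$-small. The field $M$ lies in $K_X$. If $M'|K'$ corresponds to $M|K$ under $\sigma$,
then $\gamma(\sigma)$ extends to an isomorphism $\gamma_M:M\to M'$ with
$\sigma(x)=\gamma_M\,x\,\gamma_M^{-1}$ for all $x\in G(M|K)$.
\end{itheorem}

The closest earlier work in method is Ivanov's paper \cite{Iv3}. It introduced the class number
formula and the Tsfasman--Vl\u{a}du\c{t} theorem into the anabelian geometry of arithmetic
curves. Its results are conditional, and it takes the regulators of all coverings as additional
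data. We avoid regulators by working with CM extensions, where they cancel. In
section~\ref{cmsect} we show that the group recognizes such extensions. In
section~\ref{towersect} we bound the discriminants of corresponding coverings. In
section~\ref{zetasect} the norms of boundary points appear as Fourier coefficients of the
growth rate of ray class numbers, and this gives the zeta function. The field is recovered in
section~\ref{fieldsect}.

The method does not apply to fields with a complex place. We also do not prove that $\gamma$ is
injective on outer isomorphisms, nor that $\gamma(\sigma)$ matches the two boundaries for
arbitrary $X$ and $X'$ as in theorem~\ref{i1}.

\section{CM coverings}\label{cmsect}

From now on $K$ and $K'$ are totally real, and {\it all curves are $31$-small}. The reason for
the number $31$ will appear in section~\ref{towersect}. We write $d_E$ for the absolute value
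of the discriminant of a number field $E$, and $r_2(E)$ for the number of its complex places.

Let $E|K$ be a finite subextension of $K_X|K$. Let $X_E$ be the normalization of $X$ in $E$,
$S_E$ its boundary and $\m_E$ the product of the primes in $S_E$. Then
$\pi_1^t(X_E)=G(K_X|E)$, and its abelianization is the narrow ray class group modulo $\m_E$.
We put
\[
h(E)=\#\,\pi_1^t(X_E)^{ab},\qquad v(X_E)=d_E\,N\m_E .
\]
By tameness the different of $E|K$ is $\m_K\m_E^{-1}$. Therefore
\begin{equation}\label{volume}
v(X_E)=v(X)^{[E:K]} .
\end{equation}
Given $\sigma:\pi_1^t(X)\to\pi_1^t(X')$, we denote by $E'$ the subfield of $K'_{X'}$ which
corresponds to $E$. The same notation is used for infinite extensions and for characters. We
have $[E:K]=[E':K']$ and $h(E)=h(E')$.

\medskip
Let $U(E)$ be the group of totally positive units of $\cO_E$ which are $\equiv1 \bmod \m_E$,
and let $R(E)$ be its regulator. Since $S_E$ contains the primes above $2$ and $3$, no
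nontrivial root of unity is $\equiv 1 \bmod \m_E$. The class number formula for ray classes
(\cite{La}, Ch.~VI, \S3 and Ch.~VIII, \S2) therefore reads
\[
\Res_{s=1}\zeta(X_E,s)=\frac{(2\pi)^{r_2(E)}\,h(E)\,R(E)}{\sqrt{d_E}\;N\m_E}.
\]
Let $H|E$ be a quadratic extension inside $K_X$ with character $\psi$. Write $L_S(s,\psi)$ for
its $L$-function with the Euler factors at $S_E$ removed. Dividing the formula for $H$ by the
formula for $E$ and using (\ref{volume}), we obtain
\begin{equation}\label{cnf}
h(H|E):=\frac{h(H)}{h(E)}=
\frac{v(X_E)\,L_S(1,\psi)}{(2\pi)^{r_2(H)-r_2(E)}\sqrt{d_H/d_E}}\cdot\frac{R(E)}{R(H)} .
\end{equation}
We call $H|E$ a {\bf CM extension}, and $\psi$ {\bf odd}, if $E$ is totally real and $H$ is
totally imaginary. We call $\psi$ {\bf even} if $H$ is totally real. The trivial character of a
totally real field also counts as an even quadratic character.

\begin{lemma}\label{regulator}
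Let $H|E$ be as above and put $n=[E:\Q]$.

\smallskip\noindent
{\rm (i)} If $H|E$ is CM, then $R(H)/R(E)=2^{n-1}/i(E)$, where $1\leq i(E)\leq2^n$ and $i(E)$
does not depend on $H$.

\smallskip\noindent
{\rm (ii)} Otherwise $R(H)/R(E)\geq c_n\log N\m_K$, where $c_n>0$ depends only on $n$.
\end{lemma}

\begin{proof}
Let $j$ generate $G(H|E)$ and put $U^\pm=\{u\in U(H)\mid ju=u^{\pm1}\}$. The group $U^+$
consists of units of $E$ congruent to $1$ modulo $\m_E$. It contains $U(E)$ with index at most
$2^n$.

In the CM case $U^+$ consists of all such units, so this index $i(E)$ does not depend on $H$.
For $u\in U(H)$, the quotient $u/ju$ is a root of unity congruent to $1$, hence is trivial.
Thus $U(H)=U^+$, and (i) follows.

In the other case some archimedean place of $E$ splits in $H$, so $U^-$ has positive rank. Map
$U(H)$ to a euclidean space by $u\mapsto\log u=(\log|\iota u|)_{\iota:H\to{\mathbb C}}$. The
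images of $U^+$ and $U^-$ are orthogonal, and $U^+U^-$ contains all squares. Hence, up to
factors bounded in terms of $n$, the quotient $R(H)/R(E)$ is the covolume of $\log U^-$. For
$1\neq u\in U(H)$ we have
\[
N\m_K\leq N\m_H\leq|N_{H|\Q}(u-1)|\leq2^{2n}\prod_\iota\max(1,|\iota u|).
\]
Moreover $\|\log u\|\gg_n1$, because $u$ has bounded degree and is not a root of unity.
Together these bounds give $\|\log u\|\gg_n\log N\m_K$. Since $\log N\m_K\geq1$, assertion (ii)
follows from Minkowski's lattice point theorem.
\end{proof}

The factor $\log N\m_K$ in (ii) is small, but it outweighs everything that the Euler factors at
$S$ can contribute to (\ref{cnf}). This gives the following

\begin{prop}\label{cm}
Fix $K$, $K'$ and a CM extension $H|E$ with $K\subset E$. There is a number $v_0$, depending
only on these fields, with the following property. If $H\subset K_X$ and
$\max(v(X),v(X'))\geq v_0$, then $H'|E'$ is a CM extension for every isomorphism
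$\sigma:\pi_1^t(X)\to\pi_1^t(X')$.
\end{prop}

\begin{proof}
Put $k=[E:K]$, $v=v(X)$ and $l=\log\log v$, and define $v'$, $l'$ in the same way for $X'$.
The exponent $c$ and all implied constants below depend only on the fixed fields.

Let $H_1|E_1$ be any quadratic extension inside $K_X$ with $[E_1:K]=k_1\leq k$, and let $\psi$
be its character. By Mertens' theorem, $\prod_{p\mid v}(1-1/p)^{-1}\ll l$. Hence
\[
l^{-c}\ll L_S(1,\psi)/L(1,\psi)\ll l^c .
\]
The conductor of $L(s,\psi)$ is $d_{H_1}/d_{E_1}$, so the convexity bound gives
$L(1,\psi)\ll\sqrt{d_{H_1}/d_{E_1}}$. From (\ref{cnf}) and lemma~\ref{regulator} we obtain
\begin{align}
h(H_1|E_1)&\ll v^{k_1}l^{c} &&\text{always},\label{up}\\
h(H_1|E_1)&\ll v^{k_1}l^{c}/\log v &&\text{if $H_1|E_1$ is not CM},\label{upnon}\\
h(H_1|E_1)&\gg v^{k_1}l^{-c} &&\text{if $H_1|E_1$ is $H|E$ or $K(\sqrt{-3})|K$}.\label{low}
\end{align}
The same upper bounds hold for $X'$, and so does (\ref{low}) for $K'(\sqrt{-3})|K'$.

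Apply (\ref{low}) to $K(\sqrt{-3})|K$ and (\ref{up}) to the corresponding extension of $K'$.
This gives $v\,l^{-c}\ll v'\,l'^{\,c}$. By symmetry, $v'\,l'^{\,-c}\ll v\,l^{c}$. It follows
that $\log v\asymp\log v'$, $l\asymp l'$ and $v'\ll v\,l^{2c}$. If $H'|E'$ is not CM, then
\[
v^kl^{-c}\ll h(H|E)=h(H'|E')\ll v^k\,l^{(2k+1)c}/\log v .
\]
This bounds $v$, and therefore also $v'$.
\end{proof}

\section{Towers and discriminants}\label{towersect}

In this section we control the $L$-value in (\ref{cnf}) by passing to an infinite extension.

Let $T|F$ be an infinite Galois extension of a number field $F$ of degree $n$. All limits below
are taken over its finite Galois subextensions $E|F$. For a prime $\p$ of $F$, let $e_\p$ and
$f_\p$ be its ramification index and residue degree in $T$. We use the conventions $1/\infty=0$
and $N\p^{-\infty}=0$. Put
\[
g(T)=\lim_E\frac{\log d_E}{[E:F]} .
\]
The following lemma is a form of results of Ihara \cite{Ih} and Tsfasman--Vl\u{a}du\c{t}
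\cite{T-V}. We include the proof to make clear that no Riemann hypothesis is needed.

\begin{lemma}\label{tv}
Assume that $g(T)<\infty$ and that $T|F$ has only finitely many quadratic subextensions. Then
\[
\sum_\p\frac{\log N\p}{e_\p(N\p^{f_\p}-1)}\leq\tfrac12\,g(T)+O(n)
\]
with an absolute implied constant, and
\[
\lim_E\frac{\log\Res_{s=1}\zeta_E(s)}{[E:F]}=-\sum_\p\frac{\log(1-N\p^{-f_\p})}{e_\p f_\p}.
\]
\end{lemma}

\begin{proof}
Put $m=[E:F]$ and $Z(s)=(s-1)\zeta_E(s)$. For real $1\leq s\leq2$, the Hadamard product gives
\begin{equation}\label{hadamard}
\frac{Z'}{Z}(s)=\sum_\rho\re\frac1{s-\rho}-\frac12\log d_E+O(nm),
\end{equation}
where $\rho$ runs through the nontrivial zeros. All terms of the sum are positive. Thus
$-\zeta_E'/\zeta_E(s)\leq(s-1)^{-1}+\frac12\log d_E+O(nm)$ for $s>1$. Divide by $m$, pass to
the limit in $E$ and then let $s\to1$. This proves the inequality.

Let $\xi$ be the right hand side of the second formula; it is finite by the inequality. From
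now on implied constants may depend on $T$. We have $\log d_E\ll m$. By (\ref{hadamard}),
$\log Z(1)\leq\log Z(s)+O(m(s-1))$. For fixed $s>1$, the Euler product shows that
$\lim_E m^{-1}\log Z(s)\leq\xi$. Letting $s\to1$, we get
$\limsup_E m^{-1}\log Z(1)\leq\xi$.

For the lower bound we use two results of Stark (\cite{St}, lemma~3 and th.~3). The function
$\zeta_E$ has at most one zero with $|1-\rho|\leq1/(4\log d_E)$, and such a zero is real and
simple. A real simple zero of $\zeta_E$ is a zero of $\zeta_{F_1}$ for an intermediate field
$F_1$ with $[F_1:F]\leq2$. There are only finitely many such $F_1$ in $T$, so $|1-\rho|\gg1/m$
for all $\rho$. Hence, for $1\leq s\leq2$,
\[
\sum_\rho\re\frac1{s-\rho}\;\leq\;\sum_\rho\frac{|2-\rho|^2}{|1-\rho|^2}\,\re\frac1{2-\rho}
\;\ll\; m^3,
\]
where we used (\ref{hadamard}) at $s=2$. Taking $s=1+m^{-3}$, we obtain
$\log Z(1)=\log\zeta_E(s)+O(\log m)$. All Euler factors are at least $1$. Keeping only those
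above an arbitrary finite set of primes of $F$, we conclude that
$\liminf_E m^{-1}\log Z(1)\geq\xi$.
\end{proof}

Now let $F$ be a totally real finite subextension of $K_X|K$. By a {\bf tower} over $F$ we mean
an infinite Galois pro-$3$ extension $T|F$ inside $K_X$. All its layers are totally real, and
\[
g(T)=\log d_F+\sum_{\p\in S_F}\Big(1-\frac1{e_\p}\Big)\log N\p<\infty .
\]
Let $\psi$ be an odd quadratic character of $\pi_1^t(X_F)$, with associated field $F_\psi$. We
define
\begin{align*}
b(T,\psi)&=\limsup_E\frac{\log h(EF_\psi|E)}{[E:F]},\\
\delta(T,\psi)&=g(T)+\sum_{\p\text{ ramified in }F_\psi}\frac{\log N\p}{e_\p},\\
\lambda(T,\psi)&=-\sum_{\p\notin S_F}\frac1{f_\p}\log\big(1-\psi(\p)N\p^{-f_\p}\big),
\qquad \Lambda(T)=\sum_{\p\notin S_F}N\p^{-f_\p}.
\end{align*}
The number $b(T,\psi)$ is defined by the group alone. So $b(T,\psi)=b(T',\psi')$ whenever
$\psi'$ is odd as well.

\begin{prop}\label{growth}
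With $n=[F:\Q]$, we have
\[
b(T,\psi)=\log v(X_F)+c(T)-\tfrac12\,\delta(T,\psi)+\lambda(T,\psi),
\]
where $c(T)$ does not depend on $\psi$ and $|c(T)|\leq3n$. Furthermore,
\[
|\lambda(T,\psi)|\leq2\Lambda(T)\ll_n\log(2+\delta(T,\psi)).
\]
\end{prop}

\begin{proof}
Take logarithms in (\ref{cnf}) for $H=EF_\psi$ and divide by $m=[E:F]$. By (\ref{volume}), the
factor $v(X_E)$ contributes $\log v(X_F)$. By lemma~\ref{regulator}\,(i), the regulators and
the power of $2\pi$ contribute a quantity which does not depend on $\psi$ and has absolute
value at most $3n$. Let $c(T)$ be its upper limit.

The ramification indices of $E|F$ are odd. Hence the discriminant of $H|E$ is the product of
the primes of $E$ lying above those which ramify in $F_\psi|F$. It follows that
$m^{-1}\log(d_H/d_E)$ tends to $\delta(T,\psi)$. For $\p\notin S_F$, the residue degree in
$TF_\psi$ is $f_\p$ or $2f_\p$ according as $\psi(\p)=1$ or $-1$. Applying lemma~\ref{tv} to
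$T|F$ and $TF_\psi|F$ and removing the factors above the finite set $S_F$, we see that
$m^{-1}\log L_S(1,\psi|_E)$ tends to $\lambda(T,\psi)$. This proves the formula.

The bound $|\lambda|\leq2\Lambda$ is clear. Put $z=\exp(2+g(T))$. The primes with $N\p\leq z$
contribute $O(n\log\log z)$ to $\Lambda(T)$. By lemma~\ref{tv}, the others contribute at most
$(\frac12g(T)+O(n))/\log z=O(n)$. It remains to note that $g(T)\leq\delta(T,\psi)$.
\end{proof}

Towers exist. Let $\Omega$ be the maximal pro-$3$ extension of $\Q$ unramified outside
$\{7,13,19,31\}$. These four primes are congruent to $1$ modulo $3$, so $G(\Omega|\Q)$ has
generator rank $d=4$ and relation rank $r\leq4$ (\cite{Ko}, \S11). A nontrivial finite
$3$-group has $r>d^2/4$ by the Golod--Shafarevich theorem. Hence $\Omega$ is infinite. Since
$X$ is $31$-small, $F\Omega$ is a tower over $F$. We write $\omega$ for the odd character of
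$F(\sqrt{-3})|F$. The number $\delta(F\Omega,\omega)$ depends only on $F$.

\medskip
The following convention will be convenient. Let $K$ and $K'$ be fixed. A statement holds
{\bf\boldmath for sufficiently small $X$} if there is a number $B$, depending only on $K$, $K'$
and the other data fixed in the statement, such that it holds for all $B$-small
$X\subset\Spec(\cO_K)$, all $31$-small $X'\subset\Spec(\cO_{K'})$ and all isomorphisms
$\sigma:\pi_1^t(X)\to\pi_1^t(X')$. Note that $v(X)\to\infty$ as $B\to\infty$, and that a given
finite tamely ramified extension of $K$ lies in $K_X$ for sufficiently small $X$.

\begin{prop}\label{disc}
Let $M|K$ be a finite, totally real, tamely ramified extension and put $T=M\Omega$. There is a
constant $C$, depending only on $M$, $K$ and $K'$, such that for sufficiently small $X$ the
field $M'$ is totally real, the character $\omega'$ is odd, and
\[
\log d_{M'}\leq\delta(T',\omega')\leq C .
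\]
\end{prop}

\begin{proof}
The first two assertions follow from proposition~\ref{cm} for $M(\sqrt{-3})|M$.

Next consider the tower $K'\Omega$ over $K'$ together with the character of
$K'(\sqrt{-3})|K'$. By proposition~\ref{cm} for $\sigma^{-1}$, this pair corresponds to a tower
$T_1$ over $K$ and an odd character $\psi_1$. We compute $b(T_1,\psi_1)$ on both sides by
proposition~\ref{growth}. Since $-\frac12\delta+O(\log(2+\delta))$ is bounded above for
$\delta\geq0$, we find
\begin{equation}\label{volcomp}
\log v(X')-O(1)\leq b(T_1,\psi_1)\leq\log v(X)+O(1).
\end{equation}
Finally put $k=[M:K]$ and $\delta'=\delta(T',\omega')$. The same proposition gives
\begin{align*}
k\log v(X)-O(1)&\leq b(T,\omega)=b(T',\omega')\\
&\leq k\log v(X')-\tfrac12\delta'+O(\log(2+\delta')).
\end{align*}
Together with (\ref{volcomp}), this bounds $\delta'$.
\end{proof}

\section{Zeta functions}\label{zetasect}

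We now keep the tower fixed and let the odd character vary. Recall that two number fields $F$,
$F'$ have the same zeta function if and only if the permutation representations of
$G(\bar\Q|\Q)$ on $\Q[\Hom(F,\bar\Q)]$ and $\Q[\Hom(F',\bar\Q)]$ are isomorphic.

\begin{prop}\label{zeta}
If $\zeta_K\neq\zeta_{K'}$, then for sufficiently small $X$ there is no isomorphism
$\pi_1^t(X)\to\pi_1^t(X')$.
\end{prop}

\begin{proof}
Put $T=K\Omega$. By propositions~\ref{growth} and~\ref{disc}, there is a constant $C_1$,
depending only on $K$ and $K'$, such that for sufficiently small $X$
\begin{equation}\label{c1}
3\delta(T,\omega)+8\Lambda(T)\leq C_1,\qquad 3\delta(T',\omega')+8\Lambda(T')\leq C_1 .
\end{equation}

We first choose a finite group of characters, independently of $X$. Let $\nu_K(p)$ be the
number of primes of $K$ of norm $p$. For almost all $p$ it is the value of the permutation
character of $K$ at the Frobenius class of $p$. The permutation characters of $K$ and $K'$ are
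different, and both have mean value $1$. By Chebotarev's theorem, the primes with
$\nu_K(p)>\nu_{K'}(p)$ have positive density. Choose a finite set $P$ of odd primes of this
kind with
\begin{equation}\label{choiceP}
\sum_{p\in P}\log(1+1/p)>2C_1 .
\end{equation}
Let $W$ be the set of primes of $K$ whose norm lies in $P$. For each $\p\in W$ choose two even,
tamely ramified quadratic characters of $K$ whose conductors have greatest common divisor $\p$.
They exist by weak approximation: adjoin square roots of totally positive elements which are
uniformizers at $\p$ and local squares above $2$, the second element being a unit at the other
primes of the first conductor. Let $V$ be the finite group generated by all these characters.

For a prime $\p$ of $K$ and $\eta\in V$, put $t_\p(\eta)=-1$ if $\eta$ is ramified at $\p$, and
$t_\p(\eta)=1$ otherwise. Since tame inertia groups are procyclic, $t_\p$ is a character of
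$V$. By construction, for $\p\in W$ the character $t_\p$ is nontrivial and differs from
$t_{\mathfrak q}$ for every other prime $\mathfrak q$ of $K$.

Now assume that $\sigma$ exists. For sufficiently small $X$, all $\eta\in V$ are characters of
$\pi_1^t(X)$, and all the characters $\omega'\eta'$ are odd by proposition~\ref{cm}. Therefore
\begin{equation}\label{equalb}
b(T,\omega\eta)=b(T',\omega'\eta')\qquad\text{for all }\eta\in V.
\end{equation}
We expand both sides in characters of $V$. For a function $r$ on $V$, let $\|r\|$ be the sum of
the absolute values of its Fourier coefficients.

Put $\varepsilon_\p=-1$ if $\omega$ is ramified at $\p$, and $\varepsilon_\p=1$ otherwise. Then
\[
\delta(T,\omega\eta)=g(T)+\sum_{\p\in S}\frac{1-\varepsilon_\p t_\p(\eta)}2\cdot
\frac{\log N\p}{e_\p}.
\]
Proposition~\ref{growth} thus gives, with a constant independent of $\eta$,
\begin{equation}\label{fourier}
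4\,b(T,\omega\eta)=\text{const}+\sum_{\p\in S}t_\p(\eta)\log N\p+r(\eta),
\end{equation}
where
\[
r(\eta)=\sum_{\p\in S}\Big(\frac{\varepsilon_\p}{e_\p}-1\Big)t_\p(\eta)\log N\p
+4\lambda(T,\omega\eta).
\]
Only primes which ramify in $T$ or in $K_\omega$ occur in the last sum. Each of them
contributes at least $\frac23\log N\p$ to $\delta(T,\omega)$, so this sum has norm at most
$3\delta(T,\omega)$. For $\p\notin S$, the map $\eta\mapsto\eta(\p)$ is a character of $V$.
Expanding the logarithms, we see that $\eta\mapsto\lambda(T,\omega\eta)$ has norm at most
$2\Lambda(T)$. Hence $\|r\|\leq C_1$ by (\ref{c1}).

The same computation applies to $X'$. For $\p'\in S'$, let $t_{\p'}$ be the character of $V$
which takes the value $-1$ at $\eta$ exactly when $\eta'$ is ramified at $\p'$. Then
\begin{equation}\label{fourier2}
4\,b(T',\omega'\eta')=\text{const}+\sum_{\p'\in S'}t_{\p'}(\eta)\log N\p'+r'(\eta),
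\qquad\|r'\|\leq C_1 .
\end{equation}
For $\p\in W$, let $m_\p$ be the product of the norms of all $\p'\in S'$ with $t_{\p'}=t_\p$.
Comparing the coefficients of the distinct nontrivial characters $t_\p$ in (\ref{equalb}),
(\ref{fourier}) and (\ref{fourier2}), we obtain
\begin{equation}\label{ell1}
\sum_{\p\in W}|\log N\p-\log m_\p|\leq2C_1 .
\end{equation}

Let $p\in P$. If $N\p=p$ and $m_\p=p$, then there is a prime $\p'$ of norm $p$ with
$t_{\p'}=t_\p$, and different $\p$ give different $\p'$. Since $\nu_K(p)>\nu_{K'}(p)$, there
must be a prime $\p$ of norm $p$ with $m_\p\neq p$. As $m_\p$ is a positive integer, this prime
contributes at least $\log(1+1/p)$ to (\ref{ell1}). Summing over $P$, we contradict
(\ref{choiceP}).
\end{proof}

\begin{corol}\label{zetaM}
Let $M|K$ be a finite, totally real, tamely ramified extension. Then $\zeta_M=\zeta_{M'}$ for
sufficiently small $X$.
\end{corol}

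\begin{proof}
By proposition~\ref{disc} and the Hermite--Minkowski theorem, $M'$ belongs to a finite list of
totally real fields which does not depend on $X$, $X'$ or $\sigma$. If $X$ is $B$-small, then
so is $X_M$, and $\sigma$ restricts to an isomorphism $\pi_1^t(X_M)\to\pi_1^t(X'_{M'})$. Apply
proposition~\ref{zeta} to $M$ and each field of the list.
\end{proof}

\section{Reconstruction of the field}\label{fieldsect}

It remains to pass from zeta functions to fields. The use of auxiliary abelian extensions for
this purpose goes back to Uchida \cite{Uc}. The argument below, with a character ramified at
just one prime above a split prime, is a variant of the method of \cite{CSLMS}. For a field
isomorphism $\gamma$, we denote by $\gamma_*$ the induced map on characters.

\begin{prop}\label{field}
Let $V$ be a finite group of even, tamely ramified quadratic characters of $K$. For
sufficiently small $X$, there is a field isomorphism $\gamma:K\to K'$ with
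$\gamma_*\eta=\eta'$ for all $\eta\in V$.
\end{prop}

\begin{proof}
Choose an odd prime $p$ which splits completely in $K$ and above which all $\eta\in V$ are
unramified. By weak approximation, choose an even, tamely ramified quadratic character $\chi$
which is ramified at exactly one prime above $p$. By corollary~\ref{zetaM}, we may assume that
$K_\theta$ and $K'_{\theta'}$ have the same zeta function for all $\theta\in V\cup\chi V$. The
case $\theta=1$ shows that $p$ splits completely in $K'$.

Fix a place of $\bar\Q$ above $p$. It identifies the embeddings $K\to\bar\Q$ with the primes of
$K$ above $p$, and likewise for $K'$. Let $\tau$ be an element of its inertia group which
generates the tame quotient. Put $Y_\theta=\Hom(K_\theta,\bar\Q)$. Then $\tau$ interchanges the
two points of $Y_\theta$ above an embedding of $K$ if $\theta$ is ramified at the associated
prime, and it fixes all other points. So the number of primes above $p$ at which $\theta$
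ramifies is the dimension of the $(-1)$-eigenspace of $\tau$ on $\Q[Y_\theta]$. This number is
therefore the same for $\theta$ and $\theta'$.

Thus every $\eta'$ with $\eta\in V$ is unramified above $p$, and $\chi'$ is ramified at exactly
one prime above $p$. Let $\iota:K\to\bar\Q$ and $\iota':K'\to\bar\Q$ be the embeddings
belonging to the primes above $p$ at which $\chi$ and $\chi'$ ramify.

Let $\theta\in\chi V$. The $(-1)$-eigenspace of $\tau$ on $\Q[Y_\theta]$ is the line spanned by
the difference of the two points above $\iota$. The stabilizer of this line in $G(\bar\Q|\Q)$
is $G(\bar\Q|\iota K)$, and it acts on the line through $\iota_*\theta$. The same description
holds for $\theta'$ and $\iota'$. Since the two representations are isomorphic, we obtain
$\iota K=\iota'K'$ and $\iota_*\theta=\iota'_*\theta'$. Hence $\gamma=\iota'^{-1}\iota$
satisfies $\gamma_*\theta=\theta'$ for all $\theta\in\chi V$, and therefore also for all
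$\theta\in V$.
\end{proof}

The character $\chi$ of the last proof has trivial stabilizer in $\Aut(K)$. Hence there is a
least integer $x$ such that $\Aut(K)$ acts faithfully on the group $V_K$ generated by the even,
tamely ramified quadratic characters whose conductors have norm at most $x$. The group $V_K$ is
finite. Every field isomorphism $K\to K'$ carries $V_K$ onto $V_{K'}$ and is determined by its
effect on $V_K$.

\begin{proof}[Proof of theorem~\ref{i1}]
Up to isomorphism, there are only finitely many totally real fields $K'$ with
$d_{K'}\leq d_K$. Choose $B(K)\geq31$ so large that proposition~\ref{field} holds for $V=V_K$,
for all these $K'$ and for all $B(K)$-small $X$.

Let $\sigma$ be as in the theorem. If $d_{K'}\leq d_K$, the proposition applies to $\sigma$.
Otherwise it applies to $\sigma^{-1}$. In both cases $K\cong K'$, so in fact $d_K=d_{K'}$ and
it applies to $\sigma$. Define $\gamma(\sigma)$ to be the unique field isomorphism which agrees
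with $\sigma$ on $V_K$. By uniqueness, $\gamma$ respects composition and returns the given
field isomorphism if $\sigma$ is induced by one. It is trivial on inner automorphisms, because
these act trivially on characters.

To count the boundary points, let $A\subset K^\times/K^{\times2}$ be the finite group of
classes with even valuation at every prime. Class field theory gives an exact sequence
\[
A\longrightarrow\{\pm1\}^{[K:\Q]}\oplus\bigoplus_{\p\in S}k(\p)^\times/2\longrightarrow
\pi_1^t(X)^{ab}/2\longrightarrow{\rm Cl}(K)/2\longrightarrow0 .
\]
Every nontrivial element of $A$ is a local nonsquare at infinitely many primes. After enlarging
$B(K)$, we may therefore assume that the first map is injective. Since $S$ contains all primes
above $2$, the difference $\dim\pi_1^t(X)^{ab}/2-\#S$ then depends only on $K$. The same holds
for $X'$, and $K\cong K'$. Hence $\#S=\#S'$.
\end{proof}

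In the situation of the corollary in the introduction, one of the sets $\gamma(\sigma)(S)$ and
$S'$ contains the other. They have the same cardinality, so they are equal. Thus
$\gamma(\sigma)$ defines an isomorphism of the two curves, and this is the required retraction.

\begin{proof}[Proof of theorem~\ref{i2}]
By theorem~\ref{i1}, the field $K'$ is isomorphic to $K$, so it may be regarded as fixed. The
assertion for a larger extension implies the assertion for $M$. We may therefore assume that
$M$ contains $K_\eta$ for all $\eta\in V_K$.

By proposition~\ref{disc}, for sufficiently small $X$ the field $M'$ belongs to a fixed finite
list of totally real fields. Apply proposition~\ref{field} to $M$, the group $V_M$ and each
field of this list. For sufficiently small $X$ we obtain an isomorphism $\gamma_M:M\to M'$
which agrees on $V_M$ with the restriction of $\sigma$ to $\pi_1^t(X_M)$.

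Let $x\in G(M|K)$. The action of $x$ on the characters of $\pi_1^t(X_M)$ is induced by
conjugation in $\pi_1^t(X)$, so $(x_*\eta)'=\sigma(x)_*\eta'$. Since $V_M$ is stable under $x$,
the field isomorphisms $\gamma_M\,x$ and $\sigma(x)\,\gamma_M$ have the same effect on $V_M$.
Hence they are equal. In particular, $\gamma_M(K)=K'$. The restriction of $\gamma_M$ to $K$
agrees with $\sigma$ on all characters of $G(M|K)$, and these include $V_K$. This restriction
is therefore $\gamma(\sigma)$.
\end{proof}

\noindent{\bf Remark:} The proof of theorem~\ref{i1} uses only the numbers $h(E)$ for fields
$E$ contained in the maximal prosolvable subextension of $K_X|K$. Theorem~\ref{i1} and its
corollary therefore remain true for the maximal prosolvable quotients of the tame fundamental
groups.

\end{document}
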